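\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathcal R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ran}{\operatorname{Ran}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Diffusion emerging from Hamiltonian dynamics in a chain of spin-boson systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an infinite chain of interacting spins at positive temperature and density. Each spin is coupled, with arbitrary strength, to its own Ohmic Bose field, and the total dynamics is unitary. For every small nonzero tunneling matrix element we prove that the Green--Kubo integral converges to a finite, strictly positive limit. We also prove that, on the diffusive scale, density correlations obey the heat equation with the diffusion constant given by this limit. No Markov approximation or kinetic limit is involved. The result follows from an abstract criterion for diffusive resonances which needs no spectral gap.
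\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{General setup}

A small system in contact with a reservoir relaxes at rates given by resonances. K\"onenberg and Merkli \cite{KM} proved this for the spin-boson model at arbitrary coupling strength. An extended system with a conserved charge should behave differently. A density wave with wave number $k$ is expected to decay like $e^{-Dk^2t}$, and the resonance $iDk^2$ is not isolated, because products of density waves decay just as slowly. Our main result, Theorem \ref{main}, proves this law for an infinite chain of spin-boson systems. We begin with the abstract statement behind it.

Let $\K$ be a Hilbert space. For real $k$ near zero, let $U_k$ be a unitary operator on $\K$ (the propagator over one unit of time at wave number $k$) and let $P_k$ be an orthogonal projection.

\begin{itemize}
\item[{\bf (A1)}] The maps $k\mapsto U_k,P_k$ are $C^3$ in norm, and $P_k\le U_kP_kU_k^*$. There is a self-adjoint unitary $\R$ (time reversal) with $\R U_k\R=U_k^*$.
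\end{itemize}
Put $P_k^+=\R P_k\R$ and $\Theta_{m,k}=U_k^m(U_kP_kU_k^*-P_k)U_k^{-m}$. By (A1), $P_kU_k=P_kU_kP_k$, and $U_k$ maps $\Ran P_k^+$ into itself. In the application, $P_k$ and $P_k^+$ project onto the states without incoming and without outgoing radiation. The projection $\Theta_{m,k}$ selects the states whose most distant incoming quantum lies in the $m$-th unit cell. For some fixed $c>0$ let
\[
|u|_k^2=\sum_{m\ge0}e^{-cm}\|\Theta_{m,k}u\|^2 .
\]
\begin{itemize}
\item[{\bf (A2)}] (One conservation law.) $\ker(1-U_0)=\mathbb C\nu$, where $\chi:=\|\nu\|^2>0$ and $P_0\nu=\R\nu=\nu$.
\item[{\bf (A3)}] (Odd vectors radiate.) $\|(1-\R)P_ku\|\le C|u|_k$ for $u\in\Ran P_k^+$.
\item[{\bf (A4)}] (Gradients radiate.) There is a continuous family $h_k\in\K$ with $\ip{h_0}{\nu}\ne0$ and $|k|\,|\ip{h_k}{P_ku}|\le C|u|_k$ for $u\in\Ran P_k^+$.
\end{itemize}

\begin{thm}[Diffusive resonance]\label{abs}
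Assume (A1)--(A4). There is a number $0<D<\infty$ with the following properties.
\begin{enumerate}
\item For every $\phi\in\K$,
\[
\ip{\phi}{U_k^m\nu}\to e^{-D|\tau|}\ip{\phi}{\nu}\qquad\text{as } k\to0,\ k^2m\to\tau\in\mathbb R.
\]
\item For every $C^1$ family $\nu_k$ with $\nu_0=\nu$,
\[
\frac z{k^2}\ip{\nu_k}{(1-U_k)(1+z-U_k)^{-1}\nu_k}\to\chi D\qquad\text{as } z\downarrow0,\ k^2/z\to0 .
\]
\end{enumerate}
\end{thm}

\noindent{\bf Remarks and discussion.}

1. Statement (1) is the heat equation in Fourier space. Statement (2) is the Green--Kubo formula for the same constant $D$.

2. The theorem has no small parameter and assumes no gap or rate of decay. Condition (A3) makes $D$ well defined and finite, and (A4) makes it positive.

\subsection{History, relation to other work}

The spectral theory of return to equilibrium for small systems goes back to \cite{JP,BFS}. The papers \cite{KMS,KM} treat the spin-boson model of \cite{Leg} for arbitrary coupling and small tunneling, with super-Ohmic reservoirs. We keep this regime of parameters, but take Ohmic reservoirs and infinitely many spins.

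Diffusion has been derived from Hamiltonian dynamics for a \emph{single} quantum particle weakly coupled to Bose fields \cite{DFP,DF,DK}. The closest work is that of De Roeck, Fr\"ohlich and Pizzo \cite{DFP}, whose particle also meets an independent reservoir at each site. For interacting quantum chains at positive density there are one-sided bounds on diffusion constants, in \cite{Pr} for Hamiltonian dynamics and in \cite{HH,AD} for Lindblad dynamics. We know of no earlier proof of the convergence of the Green--Kubo integral to a finite nonzero limit, together with the heat equation, for an interacting quantum many-body Hamiltonian.

Several ideas are borrowed. Compressing a unitary group by removing radiation is the method of Lax and Phillips \cite{LP}, applied to classical open systems in \cite{JP2}. Section \ref{proof} follows the resolvent method of Kipnis and Varadhan \cite{KV} and uses a sector condition as in \cite{Va}. Bernardin and Olla \cite{BO} used time reversal and a gap in the odd sector to prove the existence of Green--Kubo limits for a classical chain with noise. Lemma \ref{T} is in the spirit of Kirkwood and Thomas \cite{KT}. The bound \eqref{gap} is a Bochner argument, compare \cite{BCDP}. Proposition \ref{shell} is a quasi-local relative of the detectability lemma \cite{AAV}.

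\subsection{Outline of the proof}

To prove Theorem \ref{abs} we write the resolvent applied to $\nu$, with the incoming radiation removed, as $\nu+kf$. By (A3), $f$ is bounded in a Dirichlet norm. Time reversal gives a sector condition for this norm, and therefore the equation satisfied by weak limits of $f$ has only one solution. This solution determines $D$.

For the chain, Appendix \ref{A} shows that the equilibrium vector is a quasi-local deformation of a product vector, by a map that conserves particle number. Appendix \ref{B} constructs projections onto incoming and outgoing quanta. They annihilate the equilibrium vector, and they control every other quasi-local, number-conserving operator that does so. This is where the Fermi Golden Rule enters. In Appendix \ref{C} we take the Fourier transform in the position of the leftmost excitation. All wave numbers are then represented on one space $\K$, with norm-smooth dependence on $k$.

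\section{Application to open quantum systems}

\subsection{Setup}

Each site $x\in\Z$ carries a spin $1/2$, with occupation number $n_x=\sigma_x^+\sigma_x^-$, and a free Bose field $\phi_x$ with Hamiltonian $H_{{\rm R},x}$. The formal Hamiltonian is
\[
H=\Delta\sum_xv_{x,x+1}+\sum_x\big(H_{{\rm R},x}+q_0n_x\phi_x-\mu n_x\big),
\]
where
\[
v_{x,x+1}=\sigma_x^+\sigma_{x+1}^-+\sigma_x^-\sigma_{x+1}^++\zeta n_xn_{x+1}
\]
and $\Delta,q_0,\mu,\zeta$ are real. The fields have inverse temperature $0<\beta<\infty$ and spectral density $J\ge0$ on $(0,\infty)$, which we extend to an odd function. Set
\[
g(u)=q_0\Big(\frac{J(u)}{\pi(1-e^{-\beta u})}\Big)^{1/2},\qquad \tilde g(u)=g(-u)=e^{-\beta u/2}g(u),
\]
and $\check g(s)=(2\pi)^{-1/2}\int e^{ius}g(u)du$. We assume that for some $\theta>0$
\begin{equation}\label{ohm}
ug\in L^2(\mathbb R),\qquad e^{\theta|s|}\check g\in L^2(\mathbb R),\qquad g(0)\ne0 .
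\end{equation}
This holds for $J(\omega)=\omega e^{-\omega^2/\omega_c^2}$ and every $q_0\neq0$.

We use the Araki--Woods representation in the form of \cite{JP}, omitting field modes that do not couple. The Hilbert space of one site is $\mathcal H_x=\mathbb C^2\otimes\mathbb C^2\otimes\mathcal F$, where $\mathcal F$ is the bosonic Fock space over $L^2(\mathbb R,du)$. Spin operators act on the first factor, and a prime denotes the same matrix acting on the second factor. With $\Phi(f)=a^*(f)+a(f)$, the Liouvillean of one site is
\[
L_x=d\Gamma(u)+n_x\Phi(g)-n_x'\Phi(\tilde g)-\mu(n_x-n'_x).
\]
Let ${\rm Coh}(f)$ be the normalized coherent vector with amplitude $f$, and put
\[
\xi_0=|0,0\rangle\otimes{\rm Coh}(0),\qquad \xi_1=|1,1\rangle\otimes{\rm Coh}\big((\tilde g-g)/u\big).
\]
Both vectors lie in $\ker L_x$. The KMS vector of the site is $o=\sqrt{1-\rho}\,\xi_0+\sqrt\rho\,\xi_1$, where $\rho/(1-\rho)=e^{\beta(\mu+E_r)}$ and $E_r=\frac{q_0^2}\pi\int_0^\infty J(\omega)\omega^{-1}d\omega$.

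For a finite interval $\Lambda\subset\Z$ let $L_0=\sum L_x$, $V=\sum v_{x,x+1}$ and $\Omega_0=o^{\otimes\Lambda}$. The Liouvillean and the normalized KMS vector are \cite{DJP}
\[
L=L_0+\Delta I,\qquad I=V-V',\qquad \Omega\propto e^{-\beta(L_0+\Delta V)/2}\Omega_0,
\]
and $L\Omega=0$. A \emph{local} operator is a bounded operator acting on finitely many $\mathcal H_x$. For such operators, $\omega(A)=\ip{\Omega}{A\Omega}$ and $\alpha_t(A)=e^{itL}Ae^{-itL}$ have limits as $\Lambda\uparrow\Z$ when $\Delta$ is small (Appendix \ref{A}). We denote the limits by the same symbols. We write $A_x$ for the translate of $A$, and $\omega(A;B)=\omega(AB)-\omega(A)\omega(B)$. The current $j_x=i\Delta(\sigma_x^+\sigma_{x+1}^--\sigma_x^-\sigma_{x+1}^+)$ satisfies $\partial_t\alpha_t(n_x)=\alpha_t(j_{x-1}-j_x)$. Put
\[
\chi=\sum_x\omega(n_0;n_x),\qquad \mathcal C(t)=\sum_x\omega(j_0;\alpha_t(j_x)).
\]

\subsection{The spin-boson chain at arbitrary coupling strength}

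\begin{thm}[Green--Kubo formula and heat equation]\label{main}
Fix $\beta,\mu,\zeta,q_0$ and $J$ satisfying \eqref{ohm}. There is a $\Delta_0>0$ such that the following holds for each $0<|\Delta|<\Delta_0$.
\begin{enumerate}
\item We have $\chi>0$, the limit
\[
D=\frac1\chi\lim_{\eta\downarrow0}\Re\int_0^\infty e^{-\eta t}\,\mathcal C(t)\,dt
\]
exists, and $0<D<\infty$.
\item For every local $A$, locally uniformly in $\tau\in\mathbb R$,
\[
\lim_{k\to0}\sum_xe^{ikx}\,\omega\big(A;\alpha_{\tau/k^2}(n_x)\big)=e^{-D|\tau|}\sum_x\omega(A;n_x).
\]
\end{enumerate}
\end{thm}

\noindent{\em Remarks.}
1. For $A=n_0$, the limit in (2) is $\chi e^{-D|\tau|}$, the Fourier transform of the heat kernel times $\chi$. For general $A$, (2) expresses local equilibrium. The conductivity is $\sigma=\beta\chi D$.

2. All parameters stay fixed in these limits. The statements concern equilibrium correlations. We do not prove a nonlinear hydrodynamic limit or a rate of convergence, and we use both $d=1$ and the smallness of $\Delta$.

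3. One expects $D\approx\Gamma\Delta^2$, with the hopping rate $\Gamma$ of \eqref{Gamma}, the analogue of the rate $\tau^{-1}$ in \cite{KM}. We only use $\Gamma>0$ and do not prove this asymptotic relation.

\medskip
The following result is proved in the appendices.

\begin{thm}\label{ver}
Under the hypotheses of Theorem \ref{main} there are a Hilbert space $\K$, unitary groups $U_k^t$ which are strongly continuous in $(k,t)$, and linear maps $A\mapsto\hat A(k)\in\K$, smooth in $k$, such that for local $A,B$
\[
\ip{\hat A(k)}{U_k^t\hat B(k)}=\sum_xe^{ikx}\omega(A^*;\alpha_t(B_x)).
\]
With $n=n_0$ and $j=j_0$ we have
\begin{equation}\label{cont}
(U_k^t-1)\hat n(k)=(e^{ik}-1)\int_0^tU_k^s\hat\jmath(k)\,ds .
\end{equation}
Conditions (A1)--(A4) hold for $U_k=U_k^1$ and $\nu=\hat n(0)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
In $\ip{\hat A(k)}{U_k^t\hat n(k)}$ we may replace $t$ by its integer part (by \eqref{cont}), $\hat A(k)$ by $\hat A(0)$, and $\hat n(k)$ by $\nu$. The error is $O(k)$, uniformly in $t$. So (2) follows from Theorem \ref{abs}(1), with the constant $D$ of that theorem.

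To identify $D$, let
\[
M(t)=\tfrac12\Big\|\int_0^tU_0^s\hat\jmath(0)ds\Big\|^2=\Re\int_0^t(t-s)\mathcal C(s)ds .
\]
By \eqref{cont}, $k^{-2}\Re\ip{\hat n(k)}{(1-U_k^m)\hat n(k)}$ is bounded by $Cm^2$ and tends to $M(m)$ as $k\to0$. Also
\[
(1-U_k)(1+z-U_k)^{-1}=z\sum_{m\ge0}(1+z)^{-m-1}(1-U_k^m).
\]
Letting first $k\to0$ and then $z\to0$ in Theorem \ref{abs}(2) gives
\[
z^2\sum_m(1+z)^{-m-1}M(m)\to\chi D .
\]
The function $\sqrt M$ is Lipschitz. Hence, with $e^\eta=1+z$, also $\eta^2\int_0^\infty e^{-\eta t}M(t)dt\to\chi D$. The left side equals $\Re\int_0^\infty e^{-\eta t}\mathcal C(t)dt$.
\end{proof}

\section{Proof of Theorem \ref{abs}}\label{proof}

Let $z\downarrow0$ and $0\ne k\to0$ along a sequence with $k^2/z\to s\in[0,\infty)$. Put $R_z=(1+z-U_k)^{-1}$ and $Z_k=P_kU_k$. In this section primes denote $k$-derivatives at $k=0$. We have $\|zR_z\|\le1$ and $zR_z=1+(U_k-1)R_z$. For $C^1$ families $\nu_k^\pm$ with $\nu_0^\pm=\nu$, set
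\[
F=zk^{-2}\ip{\nu_k^-}{(1-U_k)R_z\nu_k^+}.
\]
We will find a real number $D$, independent of the sequence, such that
\begin{equation}\label{goal}
F\to\chi Da,\qquad a=(1+sD)^{-1}.
\end{equation}

\subsection{A priori estimates}

Let $b_k=k^{-1}(U_k-1)\nu$ and $b_0=U'\nu$. Then $\R b_k=-U_k^*b_k$, so that for all $w$
\begin{equation}\label{odd}
2\ip{w}{b_k}=\ip{(1-\R)w+(1-U_k)w}{b_k}.
\end{equation}
In particular $b_0\perp\nu$, and by (A2) $b_0$ lies in the closure of $\Ran(1-U_0)$. Since $\|zR_z(1-U_0)\|\le C(z+|k|)$, we get $zR_zb_k\to0$, and hence $zR_z^*\R b_k\to0$. Writing $\nu_k^\pm=\nu+O(k)$, we conclude that a change of the families $\nu_k^\pm$ changes $F$ only by $o(1)$. For the constant family, $F$ is real by time reversal. From now on we take $\nu_k^-=P_k\nu$ and $\nu_k^+=P_k^+\nu$.

\begin{lem}\label{energy}
Let $v\in\Ran P_k^+$, $u=R_zv$ and $w=P_ku$. Then $u\in\Ran P_k^+$, $(1+z-Z_k)w=P_kv$, and
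\[
z\|w\|^2+\tfrac12\|(1-U_k)w\|^2=\Re\ip{w}{v},\qquad |u|_k\le C\big(\|(1-U_k)w\|+\|v\|\big).
\]
\end{lem}

\begin{proof}
We drop the index $k$. The operator $R_z$ is a power series in $U$, which gives the first claim. Apply $P$ to $(1+z)u=Uu+v$ to get the second claim, and pair the result with $w$ to get the identity. Next, $\Theta_0Uu=(1-P)Uw=(1-P)(U-1)w$ and $\Theta_{m+1}U=U\Theta_m$. By induction, $\|\Theta_mu\|\le\|(1-U)w\|+(m+1)\|v\|$.
\end{proof}

Apply the lemma to $v=k^{-1}(U_k-1)\nu_k^+$. This is $b_k$ plus $(U_k-1)$ applied to a bounded vector. By \eqref{odd} and (A3),
\[
|\ip wv|\le C\big(\|(1-U_k)w\|+\|(1-\R)w\|\big)\le C\big(\|(1-U_k)w\|+1\big).
\]
Hence $z\|w\|^2$, $\|(1-U_k)w\|$ and $\|(1-\R)w\|$ are bounded, and so is $\|kw\|$. Define $f$ and $\xi$ by
\[
P_kzR_z\nu_k^+=\nu+kf,\qquad P_k\nu_k^+=\nu+k\xi .
\]
Then $\xi$ is bounded and $f=w+\xi$. Introduce the seminorm
\[
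\|w\|_1^2=\|(1-U_0)w\|^2+\|(1-\R)w\|^2+\|(1-P_0)w\|^2 .
\]
Since $U_k-U_0$ and $P_k-P_0$ are $O(k)$, we obtain
\begin{gather}
z\|f\|^2+\|f\|_1^2\le C,\label{apr}\\
(1+z-Z_k)f=k^{-1}(Z_k-1)\nu+z\xi,\qquad F=-zk^{-1}\ip{\nu}{f-\xi}.\label{eqf}
\end{gather}

\subsection{The cell problem}

Let $\K_1$ be the completion of $\K/\mathbb C\nu$ in $\|\cdot\|_1$. Define
\[
\mathfrak a(w_1,w_2)=\ip{w_1}{(1-Z_0)w_2},\qquad \ell(w)=\ip{\nu}{Z'w}.
\]

\begin{lem}\label{cell}
Both $\mathfrak a$ and $\ell$ are bounded on $\K_1$. If $\varphi\in\K_1$ and $\mathfrak a(w,\varphi)=0$ for all $w$, then $\varphi=0$.
\end{lem}

\begin{proof}
We drop the index $0$. The operator $A=U-U^*$ anticommutes with $\R$, so
\[
1-Z=\tfrac12(1-U)^*(1-U)-\tfrac14\big((1-\R)A+A(1-\R)\big)+(1-P)U .
\]
We have $\|Aw\|\le2\|w\|_1$ and $\|(1-P)Uw\|\le2\|w\|_1$. Thus $\mathfrak a$ is bounded. Next, $\ell(w)=\ip{P'\nu}{Uw}+\ip{b_0}{\R w}$. As $PP'\nu=0$, the first term is bounded by $C\|w\|_1$. The second one is too, by \eqref{odd}.

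Now let $w_n\to\varphi$ in $\K_1$. Then $\mathfrak a(w_n,w_n)\to\mathfrak a(\varphi,\varphi)=0$. The identity
\[
2\Re\mathfrak a(w,w)=\|(1-P)Uw\|^2+\|(1-Z)w\|^2
\]
shows that $(1-U)w_n\to0$ and $(1-P)w_n=(1-P)(1-Z)w_n\to0$. The limit $y=\lim(1-\R)w_n$ exists in $\K$, and
\[
(1-U)y=\lim\big[(1-U)w_n-\R(1-U^*)w_n\big]=0 .
\]
So $y\in\mathbb C\nu$. But $\R y=-y$, hence $y=0$ and $\varphi=0$.
\end{proof}

\subsection{Passing to the limit}

By \eqref{apr}, along a subsequence $f\rightharpoonup\varphi$ in $\K_1$ and $kf\rightharpoonup\psi$ in $\K$. Since $(1-U_0)kf\to0$, we have $\psi=(a-1)\nu$ for some $a\in\mathbb C$. Pair the first equation in \eqref{eqf} with a fixed vector $w$. As $z\|f\|\to0$, the limit is
\begin{equation}\label{celleq}
\mathfrak a(w,\varphi)=\ip{w}{Z'\psi}+\ip{w}{Z'\nu}=a\ip{w}{Z'\nu}.
\end{equation}
Now pair it with $\nu/k$. Using $Z_0^*\nu=\nu$ and $\ell(\nu)=0$, we get
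\[
-F=k^{-1}\ip{\nu}{(Z_k-Z_0)f}+k^{-2}\ip{\nu}{(Z_k-1)\nu}\ \to\ \ell(\varphi)+\tfrac a2\ip{\nu}{Z''\nu}.
\]
If $s=0$, then $\psi=0$ and $a=1$ by \eqref{apr}. So \eqref{celleq} with $a=1$ has a solution $\varphi_1$. By Lemma \ref{cell}, $\varphi=a\varphi_1$ in all cases. Define
\[
D=-\chi^{-1}\big(\ell(\varphi_1)+\tfrac12\ip{\nu}{Z''\nu}\big).
\]
Then $F\to\chi Da$, and the case $s=0$ shows that $D$ is real. On the other hand, $(k^2/z)F=-\ip{\nu}{kf-k\xi}\to\chi(1-a)$. Thus $a(1+sD)=1$. The limit does not depend on the subsequence, which proves \eqref{goal}. The case $s=0$ is statement (2).

\subsection{Positivity and the heat equation}

Take $z=k^2$ and apply Lemma \ref{energy} to $v=z\nu_k^+$. Then $w=\nu+kf\rightharpoonup a\nu$, and by weak lower semicontinuity of the norm,
\[
\limsup k^{-2}|u|_k^2\le C\limsup\big(\Re\ip{w}{\nu_k^+}-\|w\|^2\big)\le C\chi(a-a^2).
\]
By (A4), $0<a^2|\ip{h_0}{\nu}|^2\le C(a-a^2)$. Hence $0<a<1$, that is, $D>0$.

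Let $\mu_k$ be the spectral measure of $U_k=e^{i\vartheta}$ in $\nu$, with $|\vartheta|\le\pi$, written in the variable $y=\vartheta/k^2$. We have
\[
\frac z{1+z-e^{i\vartheta}}=\frac z{z-i\vartheta}+O(z)
\]
uniformly in $\vartheta$. So \eqref{goal} with $z=\lambda k^2$ gives
\[
\int\frac{\lambda}{\lambda-iy}\,d\mu_k(y)\to\frac{\chi\lambda}{\lambda+D},\qquad\lambda>0 .
\]
Every vague limit point of $\mu_k$ is therefore $\chi$ times the Cauchy law of width $D$. No mass is lost, so the Fourier transforms converge locally uniformly. This is (1) for $\phi=\nu$. For $\phi=(1-U_0)w$ we have $\ip{\phi}{U_k^m\nu}=O(k)$ uniformly in $m$, and such $\phi$ are dense in $\nu^\perp$. \qed

\appendix

\section{The equilibrium vector}\label{A}

\subsection{Localized operators}

We work on a finite interval $\Lambda$ until Section \ref{inf}. Constants do not depend on $\Lambda$, on $x$, or on small $\Delta$. Let $\Lambda_\ell=\{y\in\Lambda:|y-x|\le\ell\}$ and
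\[
\|B\|_{\kappa,x}=\inf\Big\{\sum_{\ell\ge0}e^{\kappa\ell}\|B_\ell\|:\ B=\sum_\ell B_\ell,\ B_\ell\text{ supported in }\Lambda_\ell\Big\}.
\]
This norm is submultiplicative. Summing the terms up to a suitable $\ell$ into a single one gives
\begin{equation}\label{interp}
\|B\|_{\kappa,x}\le C\|B\|^{1/2}\|B\|_{2\kappa,x}^{1/2}.
\end{equation}
We write ``$B=O(\delta)$ at $x$'' if for each $\kappa$ we have $\|B\|_{\kappa,x}\le C_\kappa\delta$ for $|\Delta|\le\Delta_0(\kappa)$. Only finitely many values of $\kappa$ will be used.

The Lieb--Robinson bound holds with unbounded on-site terms \cite{NRSS}. For $B$ supported in $\Lambda_\ell$, it shows that the evolutions of $B$ in $\Lambda_m$ and in $\Lambda_{m-1}$ differ by at most $C\|B\|\sum_{n\ge m-\ell}|C\Delta t|^n/n!$. Consequently
\begin{equation}\label{LR}
\|\alpha_t(B)\|_{\kappa,x}\le C_\kappa e^{C_\kappa|\Delta t|}\|B\|_{\kappa,x}.
\end{equation}

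An operator is \emph{neutral} if it commutes with $N=\sum n_x$. Let $\R$ act on each site by exchanging the two factors $\mathbb C^2$ and reflecting $u\mapsto-u$. Then $\R L\R=-L$, and $\R$ fixes $\xi_0$ and $\xi_1$. Moreover, $\R$ is the product of the modular conjugation and complex conjugation.

\begin{lem}\label{T}
There is an invertible neutral operator $T$, commuting with $\R$, such that $\Omega\propto T\Omega_0$ and $\gamma(B)=TBT^{-1}$ satisfies
\[
\|\gamma^{\pm1}(B)-B\|_{\kappa,x}\le C_\kappa|\Delta|\,\|B\|_{\kappa+1,x}\qquad(|\Delta|\le\Delta_0(\kappa)).
\]
\end{lem}

\begin{proof}
For a set $S$ of bonds let $\Omega(S)=e^{-\beta(L_0+\Delta\sum_{b\in S}v_b)/2}\Omega_0$. In Araki's expansion of this vector, the term belonging to a sequence of $n$ bonds has norm at most $(\beta|\Delta|\|v\|/2)^n/n!$, see \cite{DJP}. Group the terms according to the set $S'\subset S$ of bonds which occur. Since $\Omega(S)$ factorizes over the connected components of $S$, M\"obius inversion shows that the group $S'$ is a tensor product. It has a factor $\omega_Y$ for each component $Y$ of $S'$ and a factor $o$ at each remaining site. If $Y$ has $|Y|$ bonds, then $\|\omega_Y\|\le(C|\Delta|)^{|Y|}$.

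The vectors $\Omega(S)$ are real and invariant under the modular conjugation, and they lie in $\ker(N-N')$. Thus $\R\omega_Y=\omega_Y$ and $N\omega_Y=N'\omega_Y$. On the sites of $Y$, let $o_Y$ be the product of the vectors $o$ and let $\Pi^M$ be the spectral projections of $N$. Put
\[
t_Y=\sum_M\|\Pi^Mo_Y\|^{-2}\,|\Pi^M\omega_Y\rangle\langle\Pi^Mo_Y| .
\]
This operator is neutral, commutes with $\R$, maps $o_Y$ to $\omega_Y$, and has norm at most $(C|\Delta|)^{|Y|}$. For complex bond variables $s_b$ define
\[
T(s)=\sum_S\prod_{b\in S}s_b\prod_{Y\text{ component of }S}t_Y,\qquad T=T(1,\dots,1).
\]
Then $T\Omega_0\propto\Omega$.

Let $|s_b|\le c/|\Delta|$ with $c$ small. We claim that switching on one bond $b$ multiplies $T(s)$ from the left by an operator $r$ with $\|r-1\|\le\frac12$. Use induction on the number of nonzero $s_b$. The new terms are the sum over $Y\ni b$ of $\prod_{b'\in Y}s_{b'}\,t_Y$, times $T(s)$ with $Y$ and its two adjacent bonds switched off. By the induction hypothesis, $\|r-1\|\le\sum_{m\ge1}m(Cc)^m2^{m+1}\le\frac12$. It follows that $\|T(s)^{\pm1}\|\le2^{|{\rm supp}\,s|}$.

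Let $B$ be supported in $\Lambda_\ell$. The holomorphic function $T(s)BT(s)^{-1}$ depends only on those components of ${\rm supp}\,s$ which touch $\Lambda_\ell$. M\"obius inversion in the variables $s_b$ therefore gives $\gamma(B)=B+\sum_SB_S$. Here $S\ne\emptyset$, the bonds of $S$ together with $\Lambda_\ell$ form an interval, and $B_S$ is supported in this interval. As a function of $s$, $B_S$ is bounded by $8^{|S|}\|B\|$ and vanishes if $s_b=0$ for some $b\in S$. The Schwarz lemma gives $\|B_S\|\le(C|\Delta|)^{|S|}\|B\|$ at $s=1$. Summing over $S$ proves the estimate for $\gamma$. The proof for $\gamma^{-1}$ is the same.
\end{proof}

\subsection{Operators annihilating $\Omega$}

Let $p_y$ be the projection onto the \emph{slow} space ${\rm span}(\xi_0,\xi_1)\subset\mathcal H_y$, and let $e\perp o$ be a unit vector in this space. For an interval $Y$, let $\Pi_Y$ be the projection onto the symmetric tensors of slow vectors. Its range is spanned by the vectors $\Pi^Mo_Y$. Put $\pi_y=1-\Pi_{\{y,y+1\}}$. For $|Y|\ge2$,
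\begin{equation}\label{poinc}
1-\Pi_Y=\sum_{y,y+1\in Y}C_y\pi_y,\qquad\sum_y\|C_y\|\le C|Y|^2 .
\end{equation}
To see this, write $\Pi_Y$ as $\prod p_y$ times the average over permutations, telescope, and factor each permutation into adjacent transpositions. Define
\[
G_y=\gamma(1-|o\rangle\langle o|_y),\qquad F_y=\gamma(1-p_y),\qquad X_y=\gamma(\pi_y).
\]
All of these annihilate $\Omega$. The operators $F_y=F_yX_y$ and $X_y$ are neutral.

\begin{lem}\label{null}
There is a $\kappa_1$ such that, if $B\Omega=0$, then for all $\psi$
\[
\|B\psi\|\le C\|B\|_{\kappa_1,x}\sum_ye^{-|x-y|}\|G_y\psi\|.
\]
If $B$ is also neutral, the same holds with $X_y$ in place of $G_y$.
\end{lem}

\begin{proof}
Let $B$ be neutral and $\|B\|_{\kappa_1,x}=1$. Decompose $\gamma^{-1}(B)$ into local terms. Averaging over $e^{i\vartheta N}$, we may take them neutral. Let $B^{(\ell)}$ be the sum of the terms up to $\ell$, and let $\Pi_\ell=\Pi_{\Lambda_\ell}$. Since $\gamma^{-1}(B)\Omega_0=0$, we have $\|B^{(\ell)}\Omega_0\|\le Ce^{-(\kappa_1-1)\ell}$. Neutrality gives $\|B^{(\ell)}\Pi_\ell\|\le C_0^\ell\|B^{(\ell)}\Omega_0\|$, where $C_0$ depends only on $\rho$. Therefore $\gamma^{-1}(B)=\sum_{\ell\ge1}Y_\ell$ with
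\[
Y_\ell=B^{(\ell)}(1-\Pi_\ell)-B^{(\ell-1)}(1-\Pi_{\ell-1}),
\]
where the last term is omitted for $\ell=1$. We have $\|Y_\ell\|\le C(C_0e^{1-\kappa_1})^\ell$. As $\Pi_\ell\le\Pi_{\ell-1}$, we also have $Y_\ell=Y_\ell(1-\Pi_\ell)$. By \eqref{poinc}, $B=\sum_{\ell,y}\gamma(Y_\ell C_y)X_y$ with $|y-x|\le\ell$. The claim follows for large $\kappa_1$.

For general $B$, use the projection onto $o^{\otimes\Lambda_\ell}$ in place of $\Pi_\ell$.
\end{proof}

\begin{lem}\label{proj}
Let $Y$ be a set of sites and let $E_Y$ be the orthogonal projection onto $\bigcap_{y\in Y}\ker G_y$. Then
\begin{equation}\label{gap}
\|(1-E_Y)\psi\|^2\le2\sum_{y\in Y}\|G_y\psi\|^2 .
\end{equation}
For each $\kappa$ there is a $\kappa'$ such that, for $|\Delta|\le\Delta_0(\kappa)$ and every $A$,
\begin{gather}
E_YA\Omega=A'\Omega,\qquad(1-E_Y)A\Omega=\sum_{y\in Y}G_y^*K_y\Omega,\label{div}\\
\|A'\|_{\kappa,x}+\sum_ye^{\kappa|y-x|}\|K_y\|_{\kappa,x}\le C\|A\|_{\kappa',x}.\nonumber
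\end{gather}
The same holds with $F_y$ in place of $G_y$. If $Y$ is the set of all sites, then $E_Y=|\Omega\rangle\langle\Omega|$ for the family $G_y$, and $\R E_Y=E_Y$ for the family $F_y$.
\end{lem}

\begin{proof}
Write $G_y=\gamma(q_y)$. We only use that $q_y$ is an on-site orthogonal projection with $q_yo=0$, so the argument covers $F_y$ too. The $G_y$ are commuting idempotents, and $G_y-G_y^*=O(\Delta)$ at $y$. For $\mathcal G=\sum_{y\in Y}G_y^*G_y$ we have
\[
\|\mathcal G\psi\|^2=\sum_{y,y'}\|G_yG_{y'}\psi\|^2+\sum_{y,y'}\ip{G_y\psi}{[G_y,G_{y'}^*]G_{y'}\psi}\ge(1-C|\Delta|)\ip{\psi}{\mathcal G\psi}.
\]
Here we kept only $y=y'$ in the first sum. This gives \eqref{gap}.

For a vector $a$ on $\Lambda_\ell$ which is a joint eigenvector of the $q_y$, put
\[
[a]=\gamma(|a\rangle\langle o^{\otimes\Lambda_\ell}|)\Omega
\]
and give it the weight $e^{(2\kappa+1)\ell}\|a\|$. By Lemma \ref{T}, $A\Omega$ is a sum of such terms with total weight at most $C\|A\|_{\kappa',x}$. If $q_ya=0$ for all $y\in Y\cap\Lambda_\ell$, then $[a]\in\Ran E_Y$ and we keep the term. Otherwise take the first $y\in Y$ with $q_ya=a$ and write
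\[
[a]=G_y[a]=G_y^*[a]+(G_y-G_y^*)[a].
\]
The part of $\gamma^{-1}(G_y-G_y^*)$ with range $m$ around $y$ maps $a$ to a sum of at most $2^{2m+1}$ joint eigenvectors on $\Lambda_{\ell+m}$. So the last term is a sum of new terms $[a']$, whose total weight is at most $C|\Delta|$ times that of $[a]$. The iteration converges and yields \eqref{div}, because $\Ran G_y^*\perp\Ran E_Y$.

If $Y$ is the set of all sites, the terms we keep are multiples of $\Omega$ for the family $G_y$. For the family $F_y$, they are built from slow vectors $a$ and so are fixed by $\R$.
\end{proof}

\begin{lem}\label{spect}
For $x,x+1$ in the interior of $\Lambda$ there are operators $h_x=|e\rangle\langle o|_x+O(\Delta)$ and $K_x=O(1)$ at $x$ with $(h_{x+1}-h_x)\Omega=X_x^*K_x\Omega$.
\end{lem}

\begin{proof}
Let $T_x$ be the operator $T$ for the chain in which the site $x$ is removed and $x-1$ is joined to $x+1$. Put
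\[
h_x=T^{*-1}T_x^*T_x\,|e\rangle\langle o|_x\,T^{-1}.
\]
Introduce bond variables as in Lemma \ref{T}, including one for the new bond, and use $T(\bar s)^*$ for the adjoints. Components which do not touch $\{x-1,x,x+1\}$ cancel. So the argument of that lemma gives the estimate on $h_x$.

Let $\mathsf u$ be the unitary which exchanges $\mathcal H_x$ and $\mathcal H_{x+1}$. Then $\mathsf uT_x\mathsf u=T_{x+1}$, and hence $T^*h_{x+1}\Omega=\mathsf uT^*h_x\Omega$. Since $\mathsf u-1=\pi_x(\mathsf u-1)$, we can take $K_x=\gamma(\mathsf u-1)^*h_x$.
\end{proof}

\subsection{Infinite volume}\label{inf}

The terms in the expansions of Lemmas \ref{T} and \ref{spect} do not depend on $\Lambda$, as long as their supports fit into $\Lambda$. So $\gamma$, $h_x$ and, by the Lieb--Robinson bound, $\alpha_t$ have translation covariant norm limits as $\Lambda\uparrow\Z$.

The iteration in Lemma \ref{proj} expresses $\omega(A)$ as an absolutely convergent series of such terms. Thus $\omega$ converges, uniformly on the unit ball of each local algebra. The limit is locally normal and invariant under translations, $\alpha_t$ and $\R$. It tends to the product state as $\Delta\to0$. By \eqref{div} and $\|G_yB\Omega\|\le\|[G_y,B]\|$, truncated two-point functions decay exponentially, uniformly in $\Lambda$ and $\Delta$.

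Let $(\mathcal H,\Omega)$ be the GNS space of the limit state on the norm closure of the local operators. It carries the translation $\mathsf S$, the reversal $\R$, and the strongly continuous group $U^tA\Omega=\alpha_t(A)\Omega$. Lemma \ref{spect} passes to the limit. So do Lemma \ref{null} and Proposition \ref{obs} below, for limits of finite-volume operators $B$: first take $\psi=A\Omega$, then use density. The proof of Lemma \ref{proj} applies in $\mathcal H$ without change, with \eqref{gap} for infinite $Y$ following by monotone convergence.

\section{Incoming and outgoing radiation}\label{B}

\subsection{Asymptotic projections}

Let $\Lambda$ be finite. In the variable $s$ dual to $u$, the free evolution $e^{-itu}$ is the translation by $t$. Let $q_x^\pm(r)$ be the projection onto states in which reservoir $x$ has at least one quantum in the half-line $\pm s>r$. Define
\[
Q_x^\pm(r)=\lim_{t\to\infty}\alpha_{\pm t}\big(q_x^\pm(r+t)\big).
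\]
An upper index $0$ refers to $\Delta=0$.

On the sector $(n_x,n_x')=(a,b)$ put $f=a\check g-b\check{\tilde g}$. There $e^{-itL_x}$ is, up to a phase, the free evolution followed by the Weyl displacement by $-i\int_{s-t}^sf$. So the limit exists in norm for $\Delta=0$. The operator $1-Q_x^{\pm,0}(r)$ projects the field on $\pm s>r$ onto the coherent state with amplitude $c^\pm$, where
\begin{equation}\label{cpm}
c^+(s)=i\int_s^\infty f,\qquad c^-(s)=-i\int_{-\infty}^sf,\qquad c^+-c^-=i\sqrt{2\pi}\,(a-b)g(0).
\end{equation}
By \eqref{ohm}, $\|Q_x^{\pm,0}(r)-q_x^\pm(r)\|\le Ce^{-\theta r}$. The operator $I$ commutes with $q_x^\pm(r)$, so $\|[I,Q_x^{\pm,0}(r)]\|\le Ce^{-\theta r}$. Cook's argument now gives the norm limit for all $\Delta$:
\begin{equation}\label{cook}
Q_x^\pm(r)=Q_x^{\pm,0}(r)\pm i\Delta\int_0^\infty\alpha_{\pm t}\big([I,Q_x^{\pm,0}(r+t)]\big)dt .
\end{equation}
The $Q_x^\pm(r)$ are neutral projections, decreasing in $r$. Those with the same sign commute. Since $L\Omega=0$ and $q_x^\pm(r)\to0$ strongly as $r\to\infty$, we have $Q_x^\pm(r)\Omega=0$. Moreover,
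\begin{equation}\label{cov}
\alpha_t(Q_x^\pm(r))=Q_x^\pm(r\mp t),\qquad\R Q_x^+(r)\R=Q_x^-(r),
\end{equation}
and $\|Q_x^\pm(r)-q_x^\pm(r)\|\le Ce^{-\theta r}$.

Fix $r_0>0$, to be chosen below, and write $Q_x^\pm=Q_x^\pm(-r_0)$. By \eqref{LR} and \eqref{cook}, $Q_x^\pm(r)=O(1)$ at $x$, uniformly in $r\ge-r_0$, and these operators converge in norm as $\Lambda\uparrow\Z$. For such $r$,
\begin{equation}\label{comm}
\big\|[Q_x^+,Q_y^-(r)]\big\|_{\kappa_1,x}\le Ce^{-|x-y|-cr}.
\end{equation}
Indeed, by \eqref{cov} we may shift both arguments to $(r-r_0)/2$ without changing the operator norm. The $q^\pm$ commute, so this norm is at most $Ce^{-\theta r/2}$. By locality, the norm $\|\cdot\|_{2\kappa_1,x}$ is at most $Ce^{-2|x-y|}$. Now use \eqref{interp}.

\subsection{Radiation controls all neutral annihilators}

\begin{prop}\label{obs}
For a suitable $r_0$ and small $\Delta\ne0$, every neutral $B$ with $B\Omega=0$ satisfies
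\[
\|B\psi\|\le C|\Delta|^{-1}\|B\|_{\kappa_1,x}\sum_ye^{-|x-y|/2}\big(\|Q_y^+\psi\|+\|Q_y^-\psi\|\big).
\]
\end{prop}

\begin{proof}
\emph{Step 1: one site.} If $a=b$, then $c^+=c^-$. The projections $1-Q_y^{\pm,0}$ then commute, and their product is $p_y$. If $a\ne b$, the two coherent states differ on $(-r_0,r_0)$ by \eqref{cpm}, and the product has norm less than one. Hence
\begin{equation}\label{one}
1-p_y=A_y(Q_y^{+,0}+Q_y^{-,0})
\end{equation}
with a bounded neutral on-site operator $A_y$.

\emph{Step 2: the Golden Rule.} Consider the sector in which $y$ has $(a,b)=(1,0)$ and $y+1$ has $(a,b)=(0,1)$. The component of $I(\xi_0\otimes\xi_1)$ in this sector is $w=\sigma_y^+\xi_0\otimes\sigma_{y+1}^-\xi_1$. Evolving the two coherent vectors explicitly gives
\[
\ip{\sigma^+\xi_0}{e^{-itL_y}\sigma^+\xi_0}=e^{it(\mu+E_r)-\mathcal Q(t)},\quad
\ip{\sigma^-\xi_1}{e^{-itL_{y+1}}\sigma^-\xi_1}=e^{-it(\mu+E_r)-\mathcal Q(t)},
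\]
where
\[
\mathcal Q(t)=\frac{q_0^2}\pi\int_0^\infty\frac{J(\omega)}{\omega^2}\,\frac{\cosh(\beta\omega/2)-\cosh(\omega(\beta/2-it))}{\sinh(\beta\omega/2)}\,d\omega .
\]
In the strip $-\beta/2\le{\rm Im}\,t\le0$, the real part of the numerator is at least $1-\cos(\omega\Re t)$. Since $g(0)\neq0$, this gives $\Re\mathcal Q(t)\ge c|t|-C$ there. On the lower edge of the strip, $\mathcal Q$ is real. Shifting the contour, we obtain
\begin{equation}\label{Gamma}
\Gamma:=\int_{\mathbb R}\ip{w}{e^{itL_0}w}dt=\int_{\mathbb R}e^{-2\mathcal Q(t-i\beta/2)}dt>0 .
\end{equation}

In the sector $(1,0)$, restrict $c^+$ to $(-r_0,r_0)$ and subtract its mean over this interval. Call the result $c_*$. By \eqref{cpm}, $c^-$ gives the same function, and $\|c_*\|\to\infty$ as $r_0\to\infty$. Let $w_*$ be obtained from $w$ by replacing the vacuum of reservoir $y$ by
\[
{\rm Coh}(0)-e^{-\|c_*\|^2/2}\,{\rm Coh}(c_*).
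\]
On $(-r_0,r_0)$ this vector is orthogonal to both ${\rm Coh}(c^\pm)$, so $Q_y^{\pm,0}w_*=w_*$. Also
\[
|\ip{w_*-w}{e^{itL_0}w}|\le e^{-\|c_*\|^2/2}e^{-\Re\mathcal Q(t)}.
\]
We fix $r_0$ so large that $\Gamma_*=\int_{\mathbb R}\ip{w_*}{e^{itL_0}w}dt\ne0$.

\emph{Step 3: an exchange operator.} Let $\mathsf s=(\xi_0\otimes\xi_1-\xi_1\otimes\xi_0)/\sqrt2$ on the sites $y,y+1$, and set
\[
Y_y=\Delta^{-1}|\mathsf s\rangle\langle w_*|\,(Q_y^+-Q_y^-).
\]
This operator is neutral and annihilates $\Omega$. The terms $Q_y^{\pm,0}$ in \eqref{cook} cancel. Duhamel's formula and \eqref{LR} then give $Y_y=Y_y^0+O(\Delta)$ at $y$. Here $Y_y^0$ is neutral, independent of $\Delta$, and supported in $\{y-1,y,y+1\}\cap\Lambda$. Letting $\Delta\to0$ shows that $Y_y^0\Omega_0=0$.

Let $\bar p$ be the product of the $p_z$ over these sites. For $\psi=\bar p\psi$, formula \eqref{cook} gives
\[
Y_y^0\psi=-i\int_{\mathbb R}|\mathsf s\rangle\langle w_*|\,e^{itL_0}I\psi\,dt .
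\]
Only the bond $(y,y+1)$ contributes, because $a\ne b$ in $w_*$ at both of its sites. So $Y_y^0\bar p$ is $|\mathsf s\rangle$ times a linear functional on the slow space of these two sites. By neutrality and $Y_y^0\Omega_0=0$, the functional vanishes on symmetric tensors. Its value at $\xi_0\otimes\xi_1$ is $-i\Gamma_*$. Thus
\[
Y_y^0\bar p=\lambda|\mathsf s\rangle\langle\mathsf s|\bar p=\lambda\pi_y\bar p\qquad\text{with }\lambda\ne0,
\]
and therefore
\[
\pi_y=\lambda^{-1}Y_y^0+(\pi_y-\lambda^{-1}Y_y^0)(1-\bar p).
\]

\emph{Step 4: absorption.} By \eqref{one}, $1-\bar p$ is a sum of neutral local operators multiplied on the right by the $Q_z^{\pm,0}$, $|z-y|\le1$. In the last formula, replace these $Q_z^{\pm,0}$ by $Q_z^\pm$, and replace the first $Y_y^0$ by $Y_y$. This defines a neutral operator $\tilde\pi_y=\pi_y+O(\Delta)$ with $\tilde\pi_y\Omega=0$ and
\[
\|\tilde\pi_y\psi\|\le C|\Delta|^{-1}\sum_{|z-y|\le1,\ \pm}\|Q_z^\pm\psi\|.
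\]
Lemma \ref{null}, applied to $X_y-\tilde\pi_y=O(\Delta)$, gives
\[
\|X_y\psi\|\le\|\tilde\pi_y\psi\|+C|\Delta|\sum_ze^{-|y-z|}\|X_z\psi\|.
\]
Iterating, we get $\|X_y\psi\|\le C\sum_ze^{-|y-z|/2}\|\tilde\pi_z\psi\|$. Now apply Lemma \ref{null} to $B$.
\end{proof}

\subsection{Removing the incoming radiation}

From here on we work in $\mathcal H$ with $\Delta\ne0$ fixed, and constants may depend on $\Delta$. Put
\[
P^\pm(r)=\prod_{x\in\Z}(1-Q_x^\pm(r)),\qquad P=P^-(-r_0),\qquad P^+=P^+(-r_0),
\]
and $\Theta_m=P^-(m+1-r_0)-P^-(m-r_0)$. For local $A$ we have $\|Q_x^\pm(r)A\Omega\|\le C_Ae^{-|x|}$ for $r\ge-r_0$. By local normality, this quantity tends to zero as $r\to\infty$. So $P^\pm(r)\to1$ strongly.

\begin{prop}\label{shell}
There is a $c>0$ such that for all $u\in\Ran P^+$
\[
\|(1-\R)Pu\|^2+\sum_x\|X_xPu\|^2\le C\sum_{m\ge0}e^{-cm}\|\Theta_mu\|^2 .
\]
\end{prop}

\begin{proof}
Let $w=Pu$ and $a_x=\|Q_x^+w\|$. We have $Q_y^-(r)w=0$ for $r\ge-r_0$. By Proposition \ref{obs}, $\sum\|X_xw\|^2\le C\sum a_x^2$. By Lemma \ref{proj} for the family $F_y=F_yX_y$,
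\[
\|(1-\R)w\|^2\le8\sum_y\|F_yw\|^2\le C\sum_y\|X_yw\|^2 .
\]
It remains to bound $\sum a_x^2$.

Fix $x$. Let $r_{y,m}=m-r_0$ for $|y-x|\le m$, and $r_{y,m}=-r_0$ otherwise. The projections
\[
P_{x,m}=\prod_y\big(1-Q_y^-(r_{y,m})\big)
\]
increase strongly from $P_{x,0}=P$ to $1$. By \eqref{comm}, $\|[Q_x^+,P_{x,m}]\|\le Ce^{-cm}$. Since $Q_x^+u=0$, we have for each $\ell$
\[
P_{x,\ell}Q_x^+w=-\sum_{m\ge1}P_{x,\ell}Q_x^+(P_{x,m}-P_{x,m-1})u .
\]
For $m>\ell$, write $P_{x,\ell}=P_{x,\ell}P_{x,m-1}$ and commute $P_{x,m-1}$ through $Q_x^+$. This gives
\[
\|P_{x,\ell}Q_x^+w\|\le b_x:=C_\ell\sum_{m\ge1}e^{-cm}\|(P_{x,m}-P)u\| .
\]
The commutators in \eqref{comm} are neutral and annihilate $\Omega$. So by Proposition \ref{obs},
\[
\|(1-P_{x,\ell})Q_x^+w\|\le\sum_y\big\|[Q_y^-(r_{y,\ell}),Q_x^+]w\big\|\le Ce^{-c\ell}\sum_ze^{-|x-z|/2}a_z .
\]
Choose $\ell$ so that the kernel on the right has $\ell^1$ norm at most $\frac12$. The sequence $a$ is bounded, so we can iterate, and we obtain $\|a\|_{\ell^2}\le2\|b\|_{\ell^2}$.

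Finally, all the $Q^-$ commute. At a point of their joint spectrum, $P_{x,m}-P$ can be nonzero only if some $Q_y^-$ equals one and all such $y$ are within distance $m$ of $x$. This happens for at most $2m+1$ values of $x$. Since $P_{x,m}\le P^-(m-r_0)$, we get
\[
\sum_x(P_{x,m}-P)\le(2m+1)(\Theta_0+\dots+\Theta_{m-1}).
\]
The claim follows, with a smaller $c$.
\end{proof}

\section{Proof of Theorem \ref{ver}}\label{C}

\subsection{The position of the leftmost excitation}

Let $E_x$ be the orthogonal projection onto $\bigcap_{y<x}\ker G_y$, and let $d_x=E_x-E_{x+1}$. Call $A$ \emph{localized} if $\|A\|_{\kappa_0,0}<\infty$, where $\kappa_0$ is a fixed large number. For such $A$, \eqref{gap} and \eqref{div} give
\begin{align*}
\|(1-E_x)A\Omega\|&\le Ce^{-|x|}\|A\|_{\kappa_0,0}&&(x\le0),\\
\|E_x(A-\omega(A))\Omega\|&\le Ce^{-x}\|A\|_{\kappa_0,0}&&(x\ge0).
\end{align*}
In the second line we used that $E_xG_y^*=0$ for $y<x$. Hence $\Omega^\perp=\bigoplus_x\mathsf S^x\K$, with $\K=\Ran d_0$. Define
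\[
\hat A(k)=\sum_xe^{-ikx}\,\mathsf S^{-x}d_xA\Omega\ \in\K .
\]
This is smooth in $k$. We have $\widehat{A_x}=e^{-ikx}\hat A$ and $\ip{\hat A(k)}{\hat B(k)}=\sum_xe^{ikx}\omega(A^*;B_x)$. For local $A$, \eqref{div} shows that $d_0A\Omega=A'\Omega$ with $A'$ localized, and then $\hat A'(k)=d_0A\Omega$. So the vectors $\hat A(0)$ are dense in $\K$.

Let $M$ be one of the operators $U^t$, $P^\pm(r)$ with $r\ge-r_0$. It commutes with $\mathsf S$, and both $M$ and $M^*$ fix $\Omega$. We claim that
\begin{equation}\label{band}
\|d_yMd_x\|\le Ce^{-c|x-y|},
\end{equation}
uniformly in $r$ and for bounded $t$. Our class of operators is closed under adjoints. So by \eqref{gap} it suffices to show that $\|G_yM\psi\|\le Ce^{-c(x-y)}$ for $y<x$ and unit vectors $\psi\in\Ran E_x$.

For $M=U^t$, apply Lemma \ref{null} to $\alpha_{-t}(G_y)$ and use $G_z\psi=0$ for $z<x$. For $M=P^\pm(r)$, write $M=M_>M_\le$, splitting the product at the site $(x+y)/2$. Lemma \ref{null} shows that
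\[
\|(1-M_\le)\psi\|\le\sum_{z\le(x+y)/2}\|Q_z^\pm(r)\psi\|
\]
is exponentially small in $x-y$. So is $\|[G_y,M_>]\|$, and $G_y\psi=0$. This proves \eqref{band}.

Consequently, $M$ decomposes under the Fourier transform into the fibers
\[
M_k=\sum_xe^{-ikx}\,\mathsf S^{-x}d_xMd_0 ,
\]
which are norm-smooth in $k$. Identities and inequalities between such operators hold for almost every $k$, and hence for every $k$. This defines $U_k^t$ and $P_k$, and \eqref{cont} is the continuity equation.

\subsection{Conditions (A1), (A3) and (A4)}

The operator $\R$ commutes with $\mathsf S$ and with all $d_x$, so its fiber does not depend on $k$. Now (A1) follows from \eqref{cov}, and (A3) follows from Proposition \ref{shell}.

For localized $K$ we have
\[
\sum_x|\ip{\mathsf S^xX_0^*K\Omega}{\psi}|^2\le\|K\|^2\sum_x\|X_x\psi\|^2 .
\]
Together with Proposition \ref{shell}, this gives in the fibers
\begin{equation}\label{weak}
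\big|\ip{\widehat{X_0^*K}(k)}{P_ku}\big|\le C\|K\|\,|u|_k,\qquad u\in\Ran P_k^+ .
\end{equation}
By Lemma \ref{spect}, $\widehat{X_0^*K_0}(k)=(e^{-ik}-1)\hat h(k)$, where $h$ is the operator of that lemma at $x=0$. By uniform clustering,
\[
\ip{\hat h(0)}{\nu}=\sum_x\omega(h^*;n_x)\to\ip{e}{n\,o}\ne0\qquad(\Delta\to0).
\]
So (A4) holds for small $\Delta$, with the family $\hat h(k)$. In particular $\nu\ne0$.

\subsection{Condition (A2)}

By \eqref{cont}, $U_0\nu=\nu$. In finite volume $N\Omega=N'\Omega$, so $\sum_x\omega(A;n_x-n_x')=0$ for all local $A$. This gives $\R\nu=\nu$.

Let $w\in\ker(1-U_0)$. By \eqref{cov}, the norm of $P^\pm(m-r_0)_0w$ does not depend on $m\in\mathbb N$. By \eqref{band} and the strong convergence $P^\pm(r)\to1$, it tends to $\|w\|$. So $P_0w=P_0^+w=w$ and $|w|_0=0$. In particular $P_0\nu=\nu$. It remains to show that the space of such $w$ is one-dimensional.

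Define $\mathcal L(B)=\ip{w}{\hat B(0)}$ for localized $B$. This functional is translation invariant, and $\mathcal L(X_y^*B)=0$ by \eqref{weak}. We will use that
\begin{equation}\label{far}
\mathcal L(G_z^*AA'_yK)\to\omega(A')\,\mathcal L(G_z^*AK)\qquad(y\to+\infty)
\end{equation}
for localized $A,A',K$. Indeed, the vectors $G_z^*AA_y'K\Omega$ converge weakly in $\mathcal H$, by clustering. Their components in $\Ran d_x$ vanish for $x>z$. By \eqref{gap}, they decay exponentially as $x\to-\infty$, uniformly in $y\ge0$.

Let $\mathsf a_y=\gamma(|o\rangle\langle e|_y)$. Then $\mathsf a_y^*=G_y^*\mathsf a_y^*$ and $\omega(\mathsf a_y^*)=\omega(G_y^*)=0$. The operator $|o\otimes o\rangle(\langle e\otimes o|-\langle o\otimes e|)$ on the sites $0,y$ vanishes on $\Ran\Pi_{[0,y]}$. By \eqref{poinc} it has the form $\sum_zC_z\pi_z$. Applying $\gamma$ and taking adjoints, we get
\[
\mathcal L\big(\mathsf a_0^*(1-G_y^*)B\big)=\mathcal L\big(\mathsf a_y^*(1-G_0^*)B\big).
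\]
Take $B=G_z^*K$ and let $y\to\infty$. By \eqref{far}, the left side tends to $\mathcal L(\mathsf a_0^*G_z^*K)$. The right side equals $\mathcal L(G_z^*\mathsf a_y^*(1-G_0^*)K)$ and tends to zero. Thus $\mathcal L(\mathsf a_0^*G_z^*K)=0$. By \eqref{div} and continuity,
\[
\mathcal L(\mathsf a_0^*B)=\omega(B)\,\mathcal L(\mathsf a_0^*)
\]
for all localized $B$.

Suppose now that $\mathcal L(\mathsf a_0^*)=0$. We have $G_y=F_yX_y+\gamma(|e\rangle\langle o|_y)\,\mathsf a_y$, so $\mathcal L(G_y^*B)=0$ for all $y$ and $B$. By \eqref{div}, $\mathcal L=0$, and hence $w=0$. So $w$ is determined by the single number $\mathcal L(\mathsf a_0^*)$. This proves (A2) and completes the proof of Theorem \ref{ver}. \qed

\begin{thebibliography}{BCDP}

\bibitem[AD]{AD} D. Ampelogiannis, B. Doyon, \emph{Rigorous bound on hydrodynamic diffusion for chaotic open spin chains}, arXiv:2501.07749.

\bibitem[AAV]{AAV} A. Anshu, I. Arad, T. Vidick, \emph{Simple proof of the detectability lemma and spectral gap amplification}, Phys. Rev. B 93 (2016).

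\bibitem[BFS]{BFS} V. Bach, J. Fr\"ohlich, I. M. Sigal, \emph{Return to equilibrium}, J. Math. Phys. 41 (2000).

\bibitem[BO]{BO} C. Bernardin, S. Olla, \emph{Transport properties of a chain of anharmonic oscillators with random flip of velocities}, J. Stat. Phys. 145 (2011).

\bibitem[BCDP]{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, \emph{Spectral gap estimates for interacting particle systems via a Bochner-type identity}, J. Funct. Anal. 232 (2006).

\bibitem[DJP]{DJP} J. Derezi\'nski, V. Jak\v si\'c, C.-A. Pillet, \emph{Perturbation theory of $W^*$-dynamics, Liouvilleans and KMS-states}, Rev. Math. Phys. 15 (2003).

\bibitem[DF]{DF} W. De Roeck, J. Fr\"ohlich, \emph{Diffusion of a massive quantum particle coupled to a quasi-free thermal medium}, Commun. Math. Phys. 303 (2011).

\bibitem[DFP]{DFP} W. De Roeck, J. Fr\"ohlich, A. Pizzo, \emph{Quantum Brownian motion in a simple model system}, Commun. Math. Phys. 293 (2010).

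\bibitem[DK]{DK} W. De Roeck, A. Kupiainen, \emph{Diffusion for a quantum particle coupled to phonons in $d\ge3$}, Commun. Math. Phys. 323 (2013).

\bibitem[HH]{HH} X. Han, S. A. Hartnoll, \emph{Locality bound for dissipative quantum transport}, Phys. Rev. Lett. 121 (2018).

\bibitem[JP1]{JP} V. Jak\v si\'c, C.-A. Pillet, \emph{On a model for quantum friction III}, Commun. Math. Phys. 178 (1996).

\bibitem[JP2]{JP2} V. Jak\v si\'c, C.-A. Pillet, \emph{Ergodic properties of classical dissipative systems I}, Acta Math. 181 (1998).

\bibitem[KV]{KV} C. Kipnis, S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Commun. Math. Phys. 104 (1986).

\bibitem[KT]{KT} J. R. Kirkwood, L. E. Thomas, \emph{Expansions and phase transitions for the ground state of quantum Ising lattice systems}, Commun. Math. Phys. 88 (1983).

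\bibitem[KM]{KM} M. K\"onenberg, M. Merkli, \emph{On the irreversible dynamics emerging from quantum resonances}, J. Math. Phys. 57 (2016).

\bibitem[KMS]{KMS} M. K\"onenberg, M. Merkli, H. Song, \emph{Ergodicity of the spin-boson model for arbitrary coupling strength}, Commun. Math. Phys. 336 (2015).

\bibitem[LP]{LP} P. D. Lax, R. S. Phillips, \emph{Scattering Theory}, Academic Press, 1967.

\bibitem[Le]{Leg} A. J. Leggett et al., \emph{Dynamics of the dissipative two-state system}, Rev. Mod. Phys. 59 (1987).

\bibitem[NRSS]{NRSS} B. Nachtergaele, H. Raz, B. Schlein, R. Sims, \emph{Lieb--Robinson bounds for harmonic and anharmonic lattice systems}, Commun. Math. Phys. 286 (2009).

\bibitem[Pr]{Pr} T. Prosen, \emph{Lower bounds on high-temperature diffusion constants from quadratically extensive almost-conserved operators}, Phys. Rev. E 89 (2014).

\bibitem[Va]{Va} S. R. S. Varadhan, \emph{Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion}, Ann. Inst. H. Poincar\'e Probab. Statist. 31 (1995).

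\end{thebibliography}

\end{document}
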